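# Polynomial integrals of geodesic flows on surfaces: sharp gaps in every degree, and analyticity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kruglikov determined, by differential invariants, how many quadratic integrals the geodesic flow of a surface has. He conjectured that a metric of non-constant curvature has at most $(\lfloor n/2\rfloor+1)^2$ linearly independent integrals of degree $n$. We prove this conjecture and determine when equality holds. More precisely, a metric that exceeds half of this bound, rounded up, in a single degree belongs to one of four families. For these families we compute the number of integrals in all degrees, and we show that the threshold is sharp for every $n$. We also prove Matveev's conjecture that smooth polynomially superintegrable metrics on surfaces are real-analytic.

## 1. Introduction

Let $(M,g)$ be a connected $C^\infty$ surface with a metric of any signature. Let $\kappa$ be its curvature and $H=g^{ij}p_ip_j$. Let $\mathcal J_n$ be the space of integrals of the geodesic flow that are homogeneous polynomials of degree $n$ in the momenta. Throughout,
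$$\mathcal J=\bigoplus_n\mathcal J_n,\qquad d_n=\dim\mathcal J_n,\qquad k=\lfloor n/2\rfloor .$$

### Known results

One always has $d_n\le\binom{n+2}2$, with equality on simply connected surfaces of constant curvature [T]. A generic metric has no polynomial integrals other than polynomials in $H$ [KM].

By Darboux and Koenigs [D], locally $d_2\in\{1,2,3,4,6\}$. The main result of Kruglikov [K1] decides between these values, near regular points, by differential invariants. For example, when $\kappa$ is not constant, $d_2=4$ if and only if three explicit invariants $I_{4b},J_5,J_4$ vanish.

Much less was known in higher degree. For non-constant $\kappa$, [K1] proves
$$d_n\le\tbinom{n+2}2-2\qquad\text{and}\qquad d_3\le7,$$
and reports a computer calculation indicating $d_3\le6$; see also [K2]. It shows that $d_2=4$ implies $d_n=(k+1)^2$, and it conjectures that $d_n\le(k+1)^2$ whenever $\kappa$ is not constant. Matveev and Shevchishin [MS] proved the case $n=3$ for Riemannian metrics with a Killing field, and described those with $d_3=4$. I know of no proof of the conjecture in any degree $n\ge3$.

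Matveev [M] conjectured that a Riemannian surface metric with three functionally independent polynomial integrals is real-analytic in isothermal coordinates, and proved a special case.

### New results

**Theorem A.** *If $M$ is simply connected, then exactly one row of the following table holds for all $n$.*

| Type | $d_n$ | $d_1,\dots,d_6$ |
|---|---|---|
| I (constant curvature) | $\binom{n+2}2$ | $3,6,10,15,21,28$ |
| II (Darboux) | $(k+1)^2$ | $1,4,4,9,9,16$ |
| III (Matveev–Shevchishin) | $\lceil (n+1)(n+2)/6\rceil$ | $1,2,4,5,7,10$ |
| IV (Koenigs) | $\binom{k+2}2$ for even $n$, $\binom{k+1}2$ for odd $n$ | $0,3,1,6,3,10$ |
| V | at most $\beta_n:=\lceil (k+1)^2/2\rceil$ | at most $1,2,2,5,5,8$ |

*Every type occurs. There is a Riemannian metric of type V with $d_n=\beta_n$ for all $n$.*

**Corollary.**

1. *On any connected surface of non-constant curvature, $d_n\le(k+1)^2$ for all $n$.*
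2. *Let $M$ be simply connected and fix $n\ge4$. Then $d_n=(k+1)^2$ if and only if $d_2=4$. Also, $d_4=6$ if and only if $d_2=3$.*
3. *On simply connected surfaces the possible values of $d_3$ are exactly $0,1,2,4,10$, and $d_3\ge3$ forces a Killing field.*

By part 2, Kruglikov's equations $I_{4b}=J_5=J_4=0$ characterize the submaximal metrics in every degree $n\ge4$. Part 3 removes the Killing field hypothesis from the cubic gap theorem of [MS].

**Theorem B.** *Suppose that $\mathcal J$ contains three algebraically independent elements, for instance three functionally independent ones. Then $M$ has a real-analytic atlas, compatible with its smooth structure, in which $g$ is analytic. If $g$ is Riemannian, it is analytic in every isothermal chart.*

Neither theorem is restricted to regular points.

### Method

When there are many integrals, their ratios form the function field of an algebraic surface $X$. The geodesics through a point of $M$ form a rational curve $C$ on $X$. The Poisson bracket computes $K_X\cdot C$, and the theory of linear systems then counts the integrals.

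Viewing points as rational curves in the space of geodesics is the twistor idea of Hitchin [H] and LeBrun–Mason [LM]. Algebraic dependence among polynomial integrals was used by Matveev [M].

We use the following standard fact [W, BCEG].

**Prolongation.** Taking $n$-jets identifies the integrals of degree $n$ with the parallel sections of a linear connection on a vector bundle of rank $\binom{n+2}2$. The coefficients of this connection are polynomials in $g$, its derivatives and $1/\det g$. In particular, an element of $\mathcal J$ is determined by its Taylor series at any point of $M$.

## 2. Integrals over a differential field

Fix a point of $M$ and coordinates $x_1,x_2$ centred there, and replace $g$ by its Taylor series. Let $\mathbb F$ be an algebraic closure of the fraction field of $\mathbb C[[x_1,x_2]]$. The derivations $\partial_1,\partial_2$ extend uniquely to $\mathbb F$. They commute, and their common kernel is $\mathbb C$.

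On $\mathbb F(p_1,p_2)$ put
$$\{F,G\}=\sum_i(F_{p_i}G_{x_i}-F_{x_i}G_{p_i}),\qquad D=\tfrac12\{H,\cdot\},\qquad v_i=Dx_i=\sum_jg^{ij}p_j .$$
Let $A_n$ be the complex vector space of forms of degree $n$ in $\mathbb F[p_1,p_2]$ killed by $D$. Put $a_n=\dim A_n$ and $A=\bigoplus A_n$. The algebra $A$ is closed under the bracket, and Taylor expansion embeds $\mathcal J\otimes\mathbb C$ in it. Thus $d_n\le a_n$.

Let $Q_l$ be the set of fractions of degree $l$ of homogeneous elements of $A$, and put $Q=Q_0$. With $t=v_2/v_1$,
$$Q\subset\mathbb F(t),\qquad Q\cap\mathbb F=\mathbb C .$$
A nonzero homogeneous rational function of degree $l$ in $p$ has a divisor of degree $l$ on $\mathbb P^1_{\mathbb F}$. The function is a polynomial exactly when this divisor is effective. The divisor of $H$ consists of two distinct points.

**Lemma 1.** *We have $a_n\le\binom{n+2}2$. If $a_1\ge2$, then $\kappa\in\mathbb C$.*

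*Proof.* Let $F_1,\dots,F_d\in A_n$ be independent over $\mathbb C$. Put
$$S_i=\Big\{c\in\mathbb F^d:\ \sum_jc_j\,\partial^\alpha F_j=0\ \text{ for all }|\alpha|<i\Big\}.$$
The intersection of the $S_i$ is stable under $\partial_1,\partial_2$. If it were nonzero, take a nonzero vector in it of minimal support, with one entry equal to $1$. Its derivatives have smaller support, so they vanish. This contradicts the independence of the $F_j$. Hence $\bigcap S_i=0$.

For $c\in S_i$ and $|\alpha|=i$, put $T_\alpha=\sum_j c_j\partial^\alpha F_j$. Applying $\partial^\beta$ with $|\beta|=i-1$ to $DF_j=0$ gives
$$v_1T_{\beta+(1,0)}+v_2T_{\beta+(0,1)}=0 .$$
So $T_{(i,0)}$ determines all the $T_\alpha$ and is divisible by $v_2^i$. Therefore $\dim_{\mathbb F}S_i/S_{i+1}\le\max(0,n+1-i)$. Summing gives the bound.

Two linear integrals independent over $\mathbb C$ are independent over $\mathbb F$, because $Q\cap\mathbb F=\mathbb C$. The corresponding Killing fields both annihilate $\kappa$, so $\kappa\in\mathbb C$. ∎

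**Lemma 2.** *Suppose $\kappa\notin\mathbb C$. Let $A'\subset A$ be a graded subalgebra containing $H$ whose field $Q'$ of degree zero fractions has transcendence degree at most $1$. Then $\dim A'_n\le k+1$.*

*Proof.* Otherwise $A'_n$ has a basis $F_0,\dots,F_d$ with $d>n/2$. The ratios of the $F_i$ define an irreducible nondegenerate complex curve $\Gamma\subset\mathbb P^d$, so $\deg\Gamma\ge d$. They also define a nonconstant map $\mathbb P^1_{\mathbb F}\to\Gamma_{\mathbb F}$. If this map has degree $e$, then
$$e\deg\Gamma=n-\deg\gcd(F_0,\dots,F_d).$$
Hence $e=1$ and the gcd has degree less than $n/2$.

Thus $\mathbb C(\Gamma)=\mathbb C(u)$ for some $u$ with $\mathbb F(u)=\mathbb F(t)$. Since $\mathbb C(u)$ is algebraically closed in $\mathbb F(u)$, we get $Q'=\mathbb C(u)$.

Let $\xi_1,\xi_2$ be the zeros of $H$. At $\xi_j$ some $F_i$ has order less than $n/2$, so $F_i^2/H^n\in\mathbb C(u)$ has a pole there. Therefore $u(\xi_j)\in\mathbb P^1(\mathbb C)$. After a complex Möbius transformation, $\operatorname{div}u=\xi_1-\xi_2$.

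Now $Hu$ and $H/u$ are squares of independent linear forms. These forms are integrals, which contradicts Lemma 1. ∎

### The bracket as a Jacobian

When working in $\mathbb F(t)$, we extend each $\mathbb C$-derivation $\delta$ of $\mathbb F$, including $\partial_1$ and $\partial_2$, by $\delta t=0$. The geodesic equation gives
$$D':=v_1^{-1}D=\partial_1+t\partial_2+\Lambda(t)\partial_t\quad\text{on }\mathbb F(t),$$
where $\Lambda\in\mathbb F[t]$. For $u,w\in Q$ put
$$\Delta_\delta(u,w)=u_t\,\delta w-w_t\,\delta u,\qquad \Delta=\Delta_{\partial_2}.$$

From $D'u=D'w=0$ we get $\Delta_{\partial_1}=-t\Delta$. The chain rule gives $\{u,w\}=t_{p_1}\Delta_{\partial_1}+t_{p_2}\Delta_{\partial_2}$. Also
$$t_{p_2}-t\,t_{p_1}=\frac{g^{22}-2tg^{12}+t^2g^{11}}{v_1}=\frac{H}{v_1^3\det g}.$$
Therefore
$$\{u,w\}=\frac{H}{v_1^3\det g}\,\Delta(u,w).\tag{1}$$

**Lemma 3.** *Let $u,w\in Q$ be algebraically independent over $\mathbb C$. Then $Q$ is finite over $\mathbb C(u,w)$, we have $\mathbb F(u,w)=\mathbb F(t)$, and $\Delta(u,w)\ne0$.*

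*Proof.* Write $u=F_1/F_0$ and $w=F_2/F_0$ with $F_i\in A_b$. Suppose that $G_1/G_0,\dots,G_s/G_0$, with $G_i\in A_c$, are linearly independent over $\mathbb C(u,w)$. Multiplying $G_1,\dots,G_s$ by the monomials of degree $j$ in the $F_i$ gives $a_{c+bj}\ge s\binom{j+2}2$. Letting $j\to\infty$ in Lemma 1 gives $s\le b^2$. This proves finiteness.

Let $f\in\mathbb F[U,W]$ be the irreducible polynomial with $f(u,w)=0$, normalized so that one coefficient is $1$. Write $f^\delta$ for the result of applying $\delta$ to its coefficients. If $f^\delta(u,w)=0$, then $f^\delta$ is a scalar multiple of $f$, and the normalization forces $f^\delta=0$.

Applying $D'$ to $f(u,w)=0$ gives $f^{\partial_1}(u,w)+tf^{\partial_2}(u,w)=0$. Since $f\notin\mathbb C[U,W]$, both terms are nonzero. Hence
$$t=-f^{\partial_1}(u,w)/f^{\partial_2}(u,w)\in\mathbb F(u,w).\tag{2}$$
Applying $\partial_t$ and $\delta$ to $f(u,w)=0$ gives
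$$f_W(u,w)\,\Delta_\delta(u,w)=-u_t\,f^\delta(u,w).\tag{3}$$
As $u_t\neq0$, the choice $\delta=\partial_2$ shows that $\Delta(u,w)\ne0$. ∎

## 3. The algebraic surface of geodesics

In this section we assume $\operatorname{trdeg}_{\mathbb C}Q\ge2$.

By Lemma 3, $Q$ is the function field of a smooth projective complex surface $X$. The inclusion $Q\subset\mathbb F(t)$ defines a morphism
$$\phi:\mathbb P^1_{\mathbb F}\to X_{\mathbb F},$$
which is birational onto its image $C$. The curve $C$ lies in no curve defined over $\mathbb C$. So for every divisor $\Theta$ on $X$, the pullback $\phi^*\Theta$ is defined and has degree $\Theta\cdot C$.

For a rational 2-form $\omega=h\,du\wedge dw$ on $X$, put
$$\iota(\omega)=h\,\{u,w\}/H\in Q_{-3}.$$
This is well defined because the bracket is a skew biderivation. It is nonzero by (1) and Lemma 3. So $\iota$ is an isomorphism of one-dimensional $Q$-spaces.

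For $\omega\neq0$ define divisors on $\mathbb P^1_{\mathbb F}$ and on $X$ by
$$\rho=\operatorname{div}\iota(\omega)-\phi^*\operatorname{div}\omega,\qquad 
\Sigma=\operatorname{div}_X\!\big(\iota(\omega)^2H^3\big)-2\operatorname{div}\omega .$$
Neither depends on $\omega$. Writing $r=\deg\rho$, we have
$$K_X\cdot C=-3-r,\qquad \Sigma\sim-2K_X,\qquad \phi^*\Sigma=2\rho+3\operatorname{div}H.\tag{4}$$

Let $\xi\in\mathbb P^1(\mathbb F)$. After interchanging the indices if necessary, $\xi$ is given by $t=\tau\in\mathbb F$. Put $s=t-\tau$. The local ring $\mathcal O_\xi=\mathbb F[t]_{(s)}$ is stable under $\partial_t$ and under every $\delta$. Choose $u,w\in Q$ regular at $\phi(\xi)$ with $du\wedge dw$ nonzero there. Then (1) gives
$$\rho_\xi=\operatorname{ord}_\xi\Delta(u,w)\ge0.\tag{5}$$

Thus $-K_X\cdot C\ge3$ for every model $X$. Blowing up a point of $X(\mathbb C)$ that lies on $C$ lowers this number. We therefore **choose $X$ so that $C$ contains no point of $X(\mathbb C)$**. Distinct irreducible complex curves then have disjoint preimages under $\phi$.

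The next lemma is the key step.

**Lemma 4.** *Let $\varepsilon=\operatorname{ord}_\xi H\in\{0,1\}$. If $\phi(\xi)$ lies on no complex curve, then $\varepsilon=\rho_\xi=0$. If it lies on an irreducible complex curve $\Gamma$ and $e=\operatorname{ord}_\xi\phi^*\Gamma$, then*
$$(\varepsilon,\ e,\ \rho_\xi,\ \operatorname{mult}_\Gamma\Sigma)\in\{(0,1,0,0),\ (0,2,1,1),\ (1,1,0,3)\}.$$

*Proof.* In the first case (4) gives $2\rho_\xi+3\varepsilon=0$.

In the second case, let $u$ be a local equation of $\Gamma$, and let $w\in Q$ be regular along $\Gamma$ and nonconstant on it. Write
$$u=s^eu_0,\qquad w=w_0+sw_1,$$
where $u_0\in\mathcal O_\xi^\times$, $w_1\in\mathcal O_\xi$ and $w_0\in\mathbb F\setminus\mathbb C$.

The equation $D'u=0$ shows that $s$ divides $D's$. Reducing $D'w=0$ modulo $s$ then gives $(\partial_1+\tau\partial_2)w_0=0$. Since $w_0\notin\mathbb C$, it follows that $\partial_2w_0\ne0$.

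In computing $\Delta$ we may replace $\partial_2$ by $\partial_2+(\partial_2\tau)\partial_t$, which kills $s$. Hence
$$\Delta(u,w)\equiv e\,s^{e-1}u_0\,\partial_2w_0\pmod{s^e},$$
and $\rho_\xi=e-1$ by (5). Now (4) reads
$$e\operatorname{mult}_\Gamma\Sigma=2(e-1)+3\varepsilon .$$
So $e$ divides $3\varepsilon-2$, which leaves exactly the three listed cases. ∎

Call an irreducible complex curve *invisible* if it is disjoint from $C$. Among the other irreducible complex curves, let $N$ be the sum of those of multiplicity $3$ in $\Sigma$, and $B$ the sum of those of multiplicity $1$. By Lemma 4,
$$\phi^*N=\operatorname{div}H,\qquad\phi^*B=2\rho .$$
In particular $N\cdot C=2$, and $B=0$ if $r=0$.

Let $\gamma$ be the arithmetic genus of $C$. Adjunction and (4) give
$$m:=C^2=1+2\gamma+r.\tag{6}$$
So $C$ is nef and big. By the Hodge index theorem its orthogonal complement is negative definite. This has two consequences.

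First, there are only finitely many invisible curves. After blowing up points on them, their union has simple normal crossings. Let $X^\circ$ be its complement, and write $\approx$ for linear equivalence on $X^\circ$. By (4),
$$3N+B\approx-2K_X.\tag{7}$$

Second, $H^1(X,\mathcal O_X)=0$. Indeed, the Albanese map contracts the rational curve $C$. The pullback of an ample class is then nef and orthogonal to $C$, hence numerically trivial, so the Albanese map is constant. Consequently $\operatorname{Pic}X=\operatorname{Pic}X_{\mathbb F}$, and we may regard the class of $C$ as a class on $X$.

**Proposition 5.** *For every integer $j$,*
$$A_{2j}\cong H^0(X^\circ,jN),\qquad A_{2j-3}\cong H^0(X^\circ,K_X+jN).$$

*Proof.* Distinct complex curves have disjoint preimages. So a $\mathbb Q$-divisor on $X$ has effective pullback exactly when it is effective on $X^\circ$. Also, $A_n$ is the set of polynomials in $Q_n$.

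The elements of $Q_{2j}$ are $uH^j$ with $u\in Q$. Such an element has divisor $\phi^*(\operatorname{div}u+jN)$, which gives the first formula.

The elements of $Q_{2j-3}$ are $\iota(\omega)H^j$. Such an element has divisor $\phi^*(\operatorname{div}\omega+jN+\tfrac12B)$. Since $B$ is reduced, this is effective exactly when $\operatorname{div}\omega+jN\ge0$ on $X^\circ$. ∎

## 4. Counting the integrals

**Proposition 6.** *If $\kappa\notin\mathbb C$, the sequence $(a_n)$ satisfies one of rows II–V of Theorem A.*

*Proof.* If $\operatorname{trdeg}Q\le1$, Lemma 2 gives $a_n\le k+1\le\beta_n$. Otherwise Section 3 applies.

Put $n'=n$ for even $n$ and $n'=n-r$ for odd $n$. Since $A_n$ is finite-dimensional, the sections in Proposition 5 have poles of bounded order along the invisible curves. Thus $a_n=h^0(X,\Theta)$ for a divisor $\Theta$ with $\Theta\cdot C=n'$.

For large $i$ we have $h^0(\Theta-iC)=0$, because $C$ is nef and $m>0$. Restricting repeatedly to $C$ therefore gives
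$$a_n\le\sum_{i\ge0}h^0\big(C,(\Theta-iC)|_C\big),\qquad \deg(\Theta-iC)|_C=n'-im.\tag{8}$$

For a line bundle of degree $d\ge0$ on the integral curve $C$, Riemann–Roch and Clifford's inequality give
$$h^0\le\max\big(d+1-\gamma,\ \lfloor d/2\rfloor+1\big).\tag{9}$$
This holds also when $C$ is singular: if $h^0,h^1>0$, multiplication of sections into $H^0(\omega_C)$ gives $h^0+h^1\le\gamma+1$.

Put $\psi(d)=0$ for $d<0$, $\psi(0)=1$, and $\psi(d)=d$ for $d>0$. If $\gamma\ge1$, then (9) gives $h^0\le\psi(d)$. Induction in steps of $2$ in $k$, and of $3$ in $n$, shows that
$$\sum_{i\ge0}\psi(2k-4i)=\beta_n,\qquad 
\sum_{i\ge0}\psi(n-3i)=\Big\lceil\frac{(n+1)(n+2)}6\Big\rceil.\tag{10}$$

### Case 1: $\gamma\ge1$ and $(\gamma,r)\ne(1,0)$

If $r\ge1$, then $m\ge4$ and $n'\le2k$. So (8) and (10) give $a_n\le\beta_n$.

If $r=0$, then $\gamma\ge2$ and $m\ge5$. We have $n-im\le2k-4i$, except when $n=2k+1$ and $i=0$. In that case (9) still bounds the term by $\max(2k,k+1)=\psi(2k)$. Again $a_n\le\beta_n$.

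Both subcases give row V.

### Case 2: $(\gamma,r)=(1,0)$

Here $m=3$, so (8) and (10) bound $a_n$ from above by the value in row III. We prove the reverse inequality.

Since $H^1(K_X)=0$, the restriction $H^0(K_X+C)\to H^0(\omega_C)\neq0$ is onto. Thus $K_X+C$ is effective. Its intersection with $C$ is zero, so $K_X+C\approx0$.

Put $L=K_X+2N$. By (7) with $B=0$,
$$L\cdot C=1,\qquad 2L\approx N,\qquad 3L\approx-K_X\approx C .$$
Proposition 5 becomes $A_n\cong H^0(X^\circ,nL)$.

Write $3L\sim C+Z$ with $Z$ supported on invisible curves. For $n\in\mathbb Z$ put
$$L_n=\big\lceil nL-\tfrac n3Z\big\rceil,\qquad b_n=h^0(X,K_X+C+L_n).$$
Then $b_n\le a_n$, $b_0\ge1$, and $L_n\sim L_{n-3}+C$.

The Kawamata–Viehweg theorem [L, §9.1] states that $H^1(K_X+\lceil P\rceil)=0$ for every nef and big $\mathbb Q$-divisor $P$ whose fractional part has simple normal crossing support. For $n\ge1$ it applies to $P=nL-\frac n3Z$, which is numerically equivalent to $\frac n3C$. So $H^1(K_X+L_n)=0$, and the exact sequence
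$$0\to\mathcal O(K_X+L_n)\to\mathcal O(K_X+C+L_n)\to\omega_C(L_n)\to0$$
gives $b_n=b_{n-3}+n$. Hence $a_n\ge b_n\ge\sum_i\psi(n-3i)$. This is row III.

### Case 3: $\gamma=0$

Now $C\cong\mathbb P^1$. Since $H^1(\mathcal O_X)=0$, the system $|C|$ has no base points and $h^0(C)=m+2$. It maps $X$ onto a nondegenerate surface $Y\subset\mathbb P^{m+1}$. Such a surface has degree at least $m=C^2$. So the map is birational and $\deg Y=m$.

By del Pezzo's theorem [EH], $Y$ is a plane, a Veronese surface, a cone over a rational normal curve, or a smooth rational normal scroll. All of these are normal. The contracted curves are exactly the invisible ones, so $X^\circ$ is the complement of a finite set in $Y$. We may therefore compute (7) and Proposition 5 on $Y$, where $N$ is a curve of degree $2$. Note that $a_{2k+1}=h^0(K_Y+(k+2)N)$.

*The plane.* Here $a_1=h^0(\mathcal O(1))=3$, contrary to Lemma 1.

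*The Veronese surface.* Here $N$ is a line in $Y\cong\mathbb P^2$. So $a_{2k}=h^0(\mathcal O(k))$ and $a_{2k+1}=h^0(\mathcal O(k-1))$. This is row IV.

In the remaining cases let $\Phi$ be a line of the ruling. We claim that $N\not\sim2\Phi$. Otherwise each such line gives a quadratic integral with divisor $2\phi^*\Phi$, which is the square of a linear integral. Two different lines would give $a_1\ge2$, contrary to Lemma 1.

*The cone.* Its divisor class group is $\mathbb Z\Phi$, so $N\sim2\Phi$. This case does not occur.

*A smooth scroll.* This is a Hirzebruch surface. Let $E$ be a section with $E^2=-\nu\le0$. Then $K_Y\sim-2E-(\nu+2)\Phi$, and
$$h^0(kE+l\Phi)=\sum_{i=0}^k\max(0,\,l+1-i\nu).$$
Intersecting (7) with $\Phi$ gives $3N\cdot\Phi\le4$. Since $N\not\sim2\Phi$, we get $N\cdot\Phi=1$. So $N\sim E+c\Phi$ with $c\ge0$, and $\deg N=2$ forces $c\le1$. Hence
$$a_{2k}=h^0(kE+kc\Phi),\qquad a_{2k+1}=h^0\big(kE+(kc+2c-2-\nu)\Phi\big)\le a_{2k}.$$
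There are four possibilities.

- If $c=1$ and $\nu=0$, both numbers equal $(k+1)^2$. This is row II.
- If $c=1$ and $\nu=1$, they equal $\binom{k+2}2$ and $\binom{k+1}2$. This is row IV.
- If $c=1$ and $\nu\ge2$, both are at most $\lfloor(k+2)^2/4\rfloor\le\beta_n$. This is row V.
- If $c=0$, both are at most $k+1\le\beta_n$. This is row V. ∎

Applied at a point where $d\kappa\ne0$, Proposition 6 already yields Kruglikov's conjecture, since $d_n\le a_n$ and rows II–V are at most $(k+1)^2$. To obtain the exact values of $d_n$ for smooth metrics we need Theorem B.

## 5. Analyticity

We first show that the formal metric is algebraic in suitable coordinates.

Suppose $y_1,y_2\in\mathbb F$ satisfy $\det(\partial_iy_j)\neq0$. The $\mathbb F$-linear combinations of $\partial_1,\partial_2$ dual to $dy_1,dy_2$ commute. So we may use $y_1,y_2$ as coordinates, transforming $g$ and $p$ by the usual rules. Formulas (1) and (2) hold in these coordinates too.

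**Proposition 7.** *Suppose $\operatorname{trdeg}Q=2$. Then there are such coordinates $y_1,y_2$ in which all coefficients of $g$, and of every element of $A$, lie in the algebraic closure $\mathbb F_0\subset\mathbb F$ of $\mathbb C(y_1,y_2)$.*

*Proof.* Take $u,w,f$ as in Lemma 3. Let $\mathbb F_0$ be the algebraic closure of the field generated over $\mathbb C$ by the coefficients of $f$.

For a $\mathbb C$-derivation $\delta$ of $\mathbb F$, formula (3) gives
$$\lambda_\delta:=\frac{\Delta_\delta(u,w)}{\Delta(u,w)}=\frac{f^\delta(u,w)}{f^{\partial_2}(u,w)} .$$
By the chain rule, the first ratio does not depend on the algebraically independent pair in $Q$ used to compute it.

We claim that $\lambda_\delta$ has no pole at a finite point $\xi$. If $\rho_\xi=0$, this follows from (5). Otherwise use the pair from the proof of Lemma 4, where now $e=2$. Its first member is divisible by $s^2$, so $s$ divides $\Delta_\delta$, while $\Delta$ has a simple zero. This proves the claim.

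The same argument with the indices interchanged shows that $f^\delta(u,w)/f^{\partial_1}(u,w)=-\lambda_\delta/t$ has no pole at $t=\infty$. Therefore $\lambda_\delta\in\mathbb F+\mathbb Ft$.

Now $\lambda_{\partial_2}=1$ and $\lambda_{\partial_1}=-t$. Moreover $\lambda_\delta=0$ exactly when $f^\delta=0$, that is, when $\delta$ kills $\mathbb F_0$. Every derivation $\mathbb F_0\to\mathbb F$ extends to $\mathbb F$. Hence $\partial_1,\partial_2$ restrict to a basis of $\operatorname{Der}_{\mathbb C}(\mathbb F_0,\mathbb F)$. So $\mathbb F_0$ has a transcendence basis $y_1,y_2$, and $\det(\partial_iy_j)\ne0$.

Pass to these coordinates. The new coordinate derivations preserve $\mathbb F_0$, so (2) gives $t\in\mathbb F_0(u,w)$. This field has transcendence degree $1$ over $\mathbb F_0$. Thus $u$, $w$, and hence all elements of $Q$, are algebraic over $\mathbb F_0(t)$. Since $\mathbb F_0(t)$ is algebraically closed in $\mathbb F(t)$, we get $Q\subset\mathbb F_0(t)$.

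Applying this to $H\{u,w\}^2\in Q$ and using (1) gives
$$\frac{(g_{11}+2g_{12}t+g_{22}t^2)^3}{(\det g)^2}\in\mathbb F_0(t).$$
The roots of this polynomial show that $g=\mu g^0$, with $\mu\in\mathbb F$ and $g^0$ defined over $\mathbb F_0$. Its leading coefficient then gives $\mu^{-1}\in\mathbb F_0$.

Finally, for $F\in A_n$ we have $F^2/H^n\in\mathbb F_0(t)$. So the coefficients of $F$ lie in $\mathbb F_0$. ∎

The next lemma passes from Taylor series to functions. Its Baire argument is modelled on the Corominas–Sunyer Balaguer characterization of polynomials.

**Lemma 8.** *Let $h$ be a smooth real function on an open set $U\subset\mathbb R^d$. Suppose that for each $z\in U$ there is a nonzero real polynomial $\Pi$ such that $\Pi(x,h(x))$ has zero Taylor series at $z$. Then $h$ is real-analytic.*

*Proof.* Let $I_z\subset\mathbb R[x,T]$ be the ideal of polynomials with this property at $z$. It is a nonzero prime ideal that meets $\mathbb R[x]$ trivially. So it has height one and is principal. Let $\ell(z)$ be the degree of its generator. The sets $\{\ell\le j\}$ are closed, by compactness of the unit sphere in the space of polynomials of degree at most $j$.

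*Step 1. If $\ell=j$ on an open set, then $I_z$ is locally constant there.*

Let $m_\mu$ run over the monomials of degree at most $j$ in $x$ and $h(x)$. At each point $z$, the equations
$$\sum_\mu c_\mu\,\partial^\alpha m_\mu(z)=0\quad\text{for all }\alpha$$
define a line. Locally finitely many of them suffice, so the line depends smoothly on $z$. Choose a smooth local section $c(z)$ with one entry equal to $1$. Differentiating the equations shows that $\partial_ic$ lies in the same line. Its corresponding entry is $0$, so $\partial_ic=0$.

*Step 2. $I_z$ is locally constant on $U$.*

Let $S$ be the closed set of points near which $I_z$ is not constant, and suppose $S\ne\emptyset$. By Baire's theorem there is a least $j$ such that $S\cap\{\ell\le j\}$ has nonempty interior in $S$. Removing the closed set $\{\ell\le j-1\}$, we find a ball $U'\subset U$ that meets $S$, with $\ell=j$ on $U'\cap S$.

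Join any $z\in U'\setminus S$ to a point of $U'\cap S$ by a segment. Let $z'$ be the first point of $S$ on it. The ideal is constant along $[z,z')$, so $I_z\subset I_{z'}$ by continuity. Both are primes of height one, so they are equal. Hence $\ell=j$ on all of $U'$. By Step 1, $U'$ does not meet $S$, a contradiction.

*Step 3.* Locally, therefore, $\Pi(x,h(x))\equiv0$ for one polynomial $\Pi\ne0$. A continuous solution of such an equation on a ball is semialgebraic. A smooth semialgebraic function is analytic [BCR, Proposition 8.1.8]. ∎

### Proof of Theorem B

Choose homogeneous $F,G\in\mathcal J$ such that $H,F,G$ are algebraically independent. Their Taylor series at every point of $M$ remain algebraically independent. So $\operatorname{trdeg}Q=2$ at every point, and Proposition 7 applies everywhere.

Work over a coordinate disc, on the set $\{H\neq0\}\subset T^*M$. Put
$$V=\sqrt{|\det g|}\,(v_1\partial_{p_2}-v_2\partial_{p_1}).$$
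The vector fields
$$W_1=D,\qquad W_2=[V,D],\qquad W_3=V,\qquad W_4=p_1\partial_{p_1}+p_2\partial_{p_2}$$
form a frame. Indeed, $W_3,W_4$ span the vertical directions, while $W_1,W_2$ project to orthogonal vectors of squared lengths $H$ and $\pm H$. In the dual coframe, the pullback of $g$ is $H(\theta_1^2\pm\theta_2^2)$.

Let $\mathcal R$ be the smallest real algebra of functions that contains $\mathcal J$ and is stable under all the $W_i$. Its elements are polynomial in $p$.

*Step 1. Near any point $z$, the algebra $\mathcal R$ contains a coordinate system.*

In the ring of formal power series at $z$, let $I$ be the ideal generated by the Jacobian determinants of all quadruples from $\mathcal R$. Taking the Lie derivative of $df_1\wedge\dots\wedge df_4$ shows that $I$ is stable under every $W_i$. So $I$ is stable under all partial derivatives, and it is either zero or the whole ring.

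Lemma 3, applied to $F^2/H^{\deg F}$ and $G^2/H^{\deg G}$, shows that $dH\wedge dF\wedge dG\ne0$ formally. Over the fraction field, the common kernel of these three differentials is therefore spanned by $D$.

Since $W_2H=0$ and $W_2$ is independent of $D$, one of $W_2F$ and $W_2G$ is nonzero, say $W_2F$. Then $D(VF)=-W_2F\neq0$, so
$$dH\wedge dF\wedge dG\wedge d(VF)\ne0 .$$
Thus $I$ is the whole ring. Some $f_1,\dots,f_4\in\mathcal R$ therefore have nonzero Jacobian at $z$.

*Step 2. Every $h\in\mathcal R$ is analytic in the chart $f_1,\dots,f_4$.*

Take any point $z'$ of the chart, and apply Proposition 7 at its base point. Let $p'$ be the momenta of the coordinates $y$. The ring $\mathbb F_0[p_1',p_2']$ contains the integrals. It is stable under the $W_i$, which are given by the same formulas in the new coordinates. So it contains the Taylor expansions of all elements of $\mathcal R$.

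This ring has transcendence degree $4$ over $\mathbb C$. Hence the Taylor series of $f_1,\dots,f_4,h$ at $z'$ satisfy a nontrivial polynomial relation, which we may take to be real. Lemma 8 shows that $h$ is analytic.

*Step 3. Conclusion.*

The functions $H$ and $W_if_j$ lie in $\mathcal R$. So the frame and the pullback of $g$ are analytic in this chart. An analytic surface through $z$ transverse to the fibre then gives a chart of $M$ in which $g$ is analytic.

The transition maps between such charts are isometries of analytic metrics. They are linear in normal coordinates, hence analytic. In the Riemannian case, isothermal coordinates are harmonic functions, so they are analytic too. ∎

## 6. Proof of Theorem A and the Corollary

### The five types

The values of $d_1,\dots,d_4$ show that the rows are mutually exclusive. Constant curvature gives row I. Suppose that $\kappa$ is not constant and that row V fails. Then $d_n>\beta_n\ge k+1$ for some $n$.

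Choose a base point where $d\kappa\ne0$, and apply Lemma 2 to $A'=\mathcal J\otimes\mathbb C$. Its degree zero fractions have transcendence degree at least $2$, so $\mathcal J$ has transcendence degree at least $3$. By Theorem B, $g$ is analytic.

We claim that $a_n=d_n$ for all $n$. Consider the prolongation connection. For an analytic connection, the holonomy algebra is spanned by the curvature and its iterated covariant derivatives at one point [KN, Chapter II, §10]. Since $M$ is simply connected, the common kernel of these matrices at the base point has dimension $d_n$.

The rank of a matrix of power series is at least the rank of its constant term. So the common kernel over $\mathbb F$ has dimension at most $d_n$. A basis of $A_n$ gives parallel sections over $\mathbb F$, and these lie in that kernel. They are independent over $\mathbb F$, since differentiating a shortest normalized relation would show that it has constant coefficients. Thus $a_n\le d_n$, which proves the claim.

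Proposition 6 now gives row II, III or IV.

### Examples and sharpness

The metric $(x^2+4y^2+1)(dx^2+dy^2)$ has $d_2=3$ [K1, §7], so it is of type IV.

The next two examples are surfaces of revolution of the kind studied in [MS, N, V]. We verify what we need directly. Both are defined on the half-plane $x>0$, with momenta $p,q$ dual to $x,y$.

*Type III.* Let $g=dx^2+dy^2/x$. Then $H=p^2+xq^2$ and $\kappa=-3/(4x^2)$. From $Dx=p$, $Dy=xq$ and $Dp=-q^2/2$ we see that
$$yq^3+2xpq^2+\tfrac43p^3$$
is an integral. Together with $q^3$ and $qH$ it gives $d_3\ge3$, so the type is II or III. In type II the dimensions force $\mathcal J_3=q\mathcal J_2$, but this integral is not divisible by $q$. So the type is III.

*Type V, with equality in every degree.* Let $g=x^3dx^2+x\,dy^2$ and $P=p/x$. Then
$$xH=P^2+q^2,\qquad Dx=P/x^2,\qquad Dy=q/x,\qquad DP=H/(2x^2).$$
Hence
$$F=yH^2-\tfrac23qP(P^2+3q^2)$$
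is a quartic integral. Since $P^2(P^2+3q^2)^2=x^3H^3+3x^2H^2q^2-4q^6$, there is another quartic integral $G$ with
$$H^2G=F^2+\tfrac{16}9q^8 .$$

The functions $q,H,F$ are algebraically independent, and this relation is irreducible. So it generates all relations among $q,H,F,G$. The algebra they generate has Hilbert series
$$\frac{1-z^8}{(1-z)(1-z^2)(1-z^4)^2}=\sum_{n\ge0}\beta_nz^n .$$
Thus $d_n\ge\beta_n$ for all $n$. It remains to exclude types I–IV.

The homotheties $(x,y)\mapsto(\lambda x,\lambda^2y)$ act on $\mathcal J_2$ and rescale $\partial_y$. So $\partial_y$ is nilpotent on $\mathcal J_2$. If $d_2>2$, there is therefore an integral $S\notin\langle H,q^2\rangle$ of the form
$$S=y(c_1H+c_2q^2)+\alpha(x)H+\sigma(x)q^2+\mu(x)Pq .$$
We compute
$$x^2DS=P(\alpha'H+\sigma'q^2)+qH\big(c_1x+x\mu'+\tfrac12\mu\big)+q^3(c_2x-\mu').$$
So $\alpha$ and $\sigma$ are constant, $\mu'=c_2x$, and $\mu=-2c_1x-2c_2x^2$. These equations force $c_1=c_2=\mu=0$, a contradiction. Thus $d_2=2$, which excludes types I, II and IV.

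In type III the dimensions force $\mathcal J_4=q\mathcal J_3\oplus\mathbb RH^2$. But $F=yH^2$ on $q=0$, so $F$ is not in this space. The metric is therefore of type V, and $d_n=\beta_n$ for all $n$. This completes the proof of Theorem A. ∎

### Proof of the Corollary

Integrals lift injectively to the universal cover, so we may assume that $M$ is simply connected.

The difference $(k+1)^2-(n+1)(n+2)/6$ equals $(k+1)(k+2)/3$ for even $n$, and $k(k+1)/3$ for odd $n$. So row III is at most $(k+1)^2$, and strictly less for $n\ge4$. The same is immediate for rows IV and V. This proves part 1 and the first statement of part 2. The statement about $d_4$ is read from the table.

The table also shows that $d_3\in\{0,1,2,4,10\}$, and that $d_3\ge3$ implies $d_1\ge1$. The value $0$ occurs for generic metrics [KM], and $10$ for constant curvature. The three examples above give $1$, $4$ and $2$. ∎
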